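\documentclass[12pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Eis}{\mathrm{Eis}}

\begin{document}

\title{Deligne's conjecture on counting local systems: wild ramification}
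\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Deligne conjectured that the number of irreducible $\ell$-adic local systems on a curve over $\overline{\F}_q$ which have prescribed local monodromies, and are fixed by the $m$-th power of Frobenius, varies with $m$ like the number of points of a variety. We study local monodromies that are sums of distinct characters, tame or wild, in any rank and any characteristic. We prove
\begin{itemize}
\item[(1)] the conjecture, with divisibility by the order of the Picard group, if at each puncture either the ratios of the characters have a common conductor or the characters are Frobenius-invariant. No general position is assumed. This gives
\item[(2)] the conjecture for all sums of distinct characters, after a finite extension of $\F_q$. The proof rests on
\item[(3)] a character formula, uniform in $m$, drawn from the Chen--Stasinski algebraisation of higher level Deligne--Lusztig representations, and an exact count of automorphic forms with bounded Harder--Narasimhan polygon.
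\end{itemize}
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective geometrically connected curve over $\F_q$, and let $S$ be a finite set of closed points. A bar will denote base change to $\overline{\F}_q$. At each $s\in\overline S$ prescribe an $n$-dimensional $\ell$-adic representation $R_s$ of the inertia group, compatibly with the Frobenius $F$. Then $F$ permutes the set $E(R)$ of isomorphism classes of irreducible $\overline{\mathbb{Q}}_\ell$-local systems on $\overline X\setminus\overline S$ with these local monodromies. Our subject is the function
$$C_R(m):=\#E(R)^{F^m}.$$

\vspace{2mm} For $n=2$ and $S=\emptyset$, Drinfeld \cite{Dri} computed $C_R(m)$ and found an expression $\sum_i a_i\beta_i^m$, with integers $a_i$ and Weil numbers $\beta_i$, as if $E(R)$ were the set of points of a variety. Deligne \cite[Conjecture~2.15]{Del15} conjectured that this persists for every $R$, wild ramification included, and that the count in rank one appears as a factor.

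\vspace{2mm} The general results known to us concern tame ramification. Deligne--Flicker \cite{DF} treated principal unipotent monodromy at two or more closed points, and Flicker \cite{Fli} the case of one such point in rank two. H.~Yu settled the unramified case \cite{Yu1} and the tame case in rank two \cite{Yu2}. The closest work is \cite{Yu3}, which handles tame regular semisimple monodromy in any rank, under a general position hypothesis that rules out reducible local systems.

\vspace{2mm} By Lafforgue's theorem, $C_R(m)$ counts cuspidal automorphic representations over $\F_{q^m}$. Two things must be controlled as $m$ varies. The first is local: a wild supercuspidal component over $\F_q$ may become a principal series over $\F_{q^m}$. The higher level Deligne--Lusztig representations detect these components, but the varieties defining them change with $m$. The second is global: reducible local systems contribute Eisenstein series. We proceed in three steps:
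\begin{itemize}
\item Chen and Stasinski \cite{CS17,CS23} showed that a generic higher level Deligne--Lusztig representation is induced from a half level subgroup. At odd levels the inducing representation is an extension of a Heisenberg lift, whose values on semisimple elements they determined, signs included. We use this to show that the characters for all $m$ are governed by one virtual sheaf (Proposition~\ref{prop:sheaf}).
\item It follows that the dimension $D_R(m)$ of a truncated space of automorphic forms is a convergent infinite sum $\sum a_i\beta_i^m$. As it is an integer, the sum is finite (Proposition~\ref{prop:geometric}).
\item We compute $D_R(m)$ a second time, as the number of fixed points of $F^m$ on a set of semisimple local systems decorated by lattice points of a polytope (Lemma~\ref{lemm:spectral}). Induction on the rank then isolates $C_R(m)$.
\end{itemize}

\vspace{2mm} To state the outcome, suppose that $S\neq\emptyset$ and that each $R_s$ is a sum of distinct characters $\theta_1,\dots,\theta_n$. Suppose also that, at each $x\in S$, either all $\theta_i/\theta_j$ ($i\ne j$) have the same conductor, or each $\theta_i$ is fixed by $F^{\deg x}$. Our main result (Theorem~\ref{thm:main}) is that
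$$C_R(m)=\#\Pic^0_X(\F_{q^m})\cdot\sum_{i}a_i\beta_i^m\qquad(m\geq1),$$
a finite sum with $a_i\in\Z$ and $\beta_i$ Weil integers. There is no condition on $n$, on $q$, on the characteristic, or on the size of the conductors. The first alternative covers all tame regular semisimple monodromies, and the $\ell$-adic analogues of irregular singularities with regular semisimple leading term. The second can always be reached by enlarging $\F_q$ (Corollary~\ref{coro:extension}). We do not treat repeated characters or non-abelian local monodromy.

\vspace{2mm} Several ideas are borrowed. Truncation by polygons is that of Lafforgue's trace formula \cite{Laf97}, and the fact that Eisenstein contributions are measured by the zeros of Rankin--Selberg $L$-functions is central in \cite{Yu1}. We replace the trace formula by a description of Eisenstein series through Laurent polynomials, in the spirit of \cite{Kap,KSV}. The appeal to Borel's rationality theorem follows Dwork \cite{Dwo}. Much finer relations between higher level Deligne--Lusztig characters and sheaves are studied in \cite{BC,YuZ}; we need only a weak one, but for all $q$ and $m$.

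\vspace{2mm} Section~\ref{sec:prelim} collects definitions and quoted results, and Section~\ref{sec:local} contains the local theory. The main theorem is proved in Section~\ref{sec:count}, except for Lemma~\ref{lemm:spectral}, which occupies Section~\ref{sec:spectral}.

\section{Preliminaries}\label{sec:prelim}

Fix a prime $\ell\nmid q$ and an isomorphism $\overline{\mathbb{Q}}_\ell\cong\C$. Let $g_X$ be the genus of $X$, and assume from now on that $S\neq\emptyset$. The conductor of a non-trivial character $\theta$ of an inertia group is $c(\theta)=1+\mathrm{Swan}(\theta)$.

\begin{defi}\label{defi:datum}
A \emph{ramification datum} of rank $n$ is an $F$-stable family $R=(R_s)_{s\in\overline S}$, where $R_s$ is a set of $n$ distinct characters of the inertia group at $s$. We identify $R_s$ with the direct sum of its members. Let $s$ lie above $x\in S$.
\begin{itemize}
\item[(1)] $R$ is \emph{strongly generic of level $r\geq 1$} at $x$, if $c(\theta/\theta')=r$ for all $\theta\neq\theta'$ in $R_s$.
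\item[(2)] $R$ is \emph{split} at $x$, if $F^{\deg x}$ fixes every member of $R_s$.
\item[(3)] $R$ is \emph{admissible}, if (1) or (2) holds at every $x\in S$.
\end{itemize}
\end{defi}

Both (1) and (2) are preserved on enlarging $\F_q$ and on passing to subsets. If both hold at $x$, we choose one of them once and for all.

\vspace{2mm} A \emph{Weil number} is an algebraic number all of whose conjugates have absolute value $q^{j/2}$, for one $j\in\Z$. A \emph{Lefschetz function} is a finite sum $m\mapsto\sum a_i\beta_i^m$ ($m\geq1$), with $a_i\in\Z$ and $\beta_i$ Weil numbers. A \emph{trace function} on a variety $Y/\F_q$ is a family of functions on the sets $Y(\F_{q^m})$, $m\geq1$, given by the traces of Frobenius on one $\Z$-linear combination of mixed sheaves. By Grothendieck's trace formula and \cite{Del80}, trace functions are stable under products, pull-backs and summation along fibres. In particular, the sum of a trace function over $Y(\F_{q^m})$ is a Lefschetz function.

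\begin{lemm}\label{lemm:Borel}
Let $L$ be a Lefschetz function, and let $\varphi$ be a matrix whose eigenvalues are Weil numbers of absolute value $<1$. Put $f(m)=L(m)/\det(1-\varphi^m)$. If the values of $f$ are rational numbers with bounded denominators, then $f$ is a Lefschetz function, and its Weil numbers are algebraic integers.
\end{lemm}

\begin{proof}
Expanding geometric series gives $f(m)=\sum_i a_i\beta_i^m$, with $a_i\in\Z\setminus\{0\}$, distinct Weil numbers $\beta_i$, and $\sum|a_i\beta_i|<\infty$. Hence
$$\sum_{m\geq1}f(m)u^m=\sum_i\frac{a_i\beta_iu}{1-\beta_iu}$$
is meromorphic on $\C$, with a pole at each $\beta_i^{-1}$. By Borel's theorem \cite{Bor}, a power series with integer coefficients which is meromorphic on a disc of radius $>1$ is rational. So there are only finitely many $\beta_i$. They are algebraic integers by Fatou's lemma on rational power series with integer coefficients.
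\end{proof}

The lemma allows division by $\#\Pic^0_X(\F_{q^m})$, and by $\#H(\F_{q^m})$ for a connected linear algebraic group $H$, since these orders have the form $q^{jm}\det(1-\varphi^m)$ with $\varphi$ as above.

\vspace{2mm} Call a set $Y$ with a permutation $F$ a \emph{Lefschetz set}, if $m\mapsto\#Y^{F^m}$ is a Lefschetz function. Finite disjoint unions and products of Lefschetz sets are Lefschetz sets.

\begin{lemm}\label{lemm:cyclic}
Let $Y$ be the disjoint union, or the product, of sets $Y_1,\dots,Y_t$ which are permuted cyclically by $F$. If $(Y_1,F^t)$ is a Lefschetz set with respect to $q^t$, then $(Y,F)$ is a Lefschetz set.
\end{lemm}

\begin{proof}
Write $f(m)=\#Y_1^{F^{tm}}$ as the supertrace of $\varphi^m$ on a $\Z/2$-graded space $V$. Let $\Phi$ act on $V^{\oplus t}$, respectively $V^{\otimes t}$, by $\varphi$ on one component followed by the cyclic shift (with the Koszul sign rule). In the first case the supertrace of $\Phi^m$ is $tf(m/t)$ if $t\mid m$, and $0$ otherwise. In the second case it is $f(m/e)^e$, where $e=\gcd(m,t)$. These are the numbers $\#Y^{F^m}$, and the eigenvalues of $\Phi$ are Weil numbers.
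\end{proof}

Let $\K$ be the function field of $X$ and $\A$ its ring of ad\`eles. An element $g\in\GL_n(\A)$ defines a vector bundle, whose degree we denote by $\deg g$. A \emph{twist} of a cuspidal representation $\pi$ is its product with a character $z^{\deg}$, $z\in\C^\times$. The \emph{inertial type} of an irreducible representation of a local general linear group is the restriction to inertia of the Weil group part of its Langlands parameter. We use Lafforgue's theorem \cite[VI.9, VII.5, VII.6]{Laf02}, combined with Clifford theory, in the following form.

\begin{thm}\label{thm:Laf}
The twist classes of cuspidal representations $\pi$ of $\GL_\nu(\A)$, unramified outside $S$, correspond bijectively to the finite $F$-orbits $\{\cV_a\}$ of irreducible local systems on $\overline X\setminus\overline S$ of total rank $\nu$. The length $t$ of the orbit is the number of $z$ with $\pi\otimes z^{\deg}\cong\pi$. The inertial types of $\pi$ are the semisimplified local monodromies of $\bigoplus_a\cV_a$. If the central character of $\pi$ has finite order, then $\bigoplus_a\cV_a$ descends to a sheaf on $X\setminus S$ which is pure of weight $0$ and has the same Frobenius eigenvalues as $\pi$.
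\end{thm}

A local monodromy whose semisimplification is a sum of distinct characters is already semisimple, since the monodromy operator commutes with inertia.

\vspace{2mm} Now let $k$ be a completion of $\K$, with ring of integers $\cO$, uniformiser $\varpi$ and residue field $\F_{q_0}$. Put $K=K^0=\GL_n(\cO)$ and $K^i=1+\varpi^iM_n(\cO)$. In this local setting $R$ denotes a Frobenius-stable set of $n$ distinct characters of inertia. By class field theory it amounts to an unramified maximal torus $T$ of $\GL_n$, with one factor $k_j^\times$ for each Frobenius orbit in $R$, and a character $\theta$ of $T(\cO)$.

\vspace{2mm} Suppose that $R$ is strongly generic of level $r$. Its members then agree on the $r$-th unit group, so $\theta=\theta'\cdot(\eta\circ\det)$, where $\eta$ is a character of $\cO^\times$ and $\theta'$ factors through $T(\cO/\varpi^r)$. We fix $\eta$. For $r\geq2$ the character $\theta'$ is regular in Lusztig's sense, hence strongly generic in the sense of \cite[Definition~2.1, Proposition~2.2]{CS23}. For $r=1$ it is in general position. Let $|R_T^{\theta'}|$ be the Deligne--Lusztig representation of $K/K^r$, with its sign removed. We recall the following facts, writing $\theta$ for $\theta'$.

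\begin{itemize}
\item[(DL1)] $|R_T^\theta|$ is irreducible, independent of the Borel subgroup, and orthogonal to $R_{T'}^{\theta''}$ unless the two pairs are conjugate \cite{DL,Lus04}. It is parabolically induced from the representations attached to the factors $k_j^\times$ \cite[Proposition~3.3]{Chan}.
\item[(DL2)] For $r\geq2$, the characters of $K^{r-1}/K^r\cong M_n(\F_{q_0})$ in $|R_T^\theta|$ correspond to one conjugacy class of matrices. Its characteristic polynomial is separable, with irreducible factors of degrees $[k_j:k]$. Every irreducible representation with a separable characteristic polynomial arises in this way \cite[Theorem~3.7, Proposition~3.9]{CS23}. For $r=1$, the $|R_T^\theta|$ with $T$ elliptic are the cuspidal representations.
\item[(DL3)] If $T$ is elliptic, the supercuspidal representations of inertial type $R$ are those compactly induced from the extensions of $|R_T^\theta|$ to $k^\times K$; see \cite{Hen,BW,CI}.
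\end{itemize}

Finally we recall the algebraisation theorem. Let $G$ and $T$ denote the algebraic groups over $\F_{q_0}$ defined by $\GL_n$ and the torus modulo $\varpi^r$. Superscripts denote congruence subgroups, and $G_1$, $T_1$ the reductive quotients; we view $T_1$ as a subgroup of $T$. Put $l=\lceil r/2\rceil$ and $l'=\lfloor r/2\rfloor$. Let $\widetilde\theta$ be the inflation of $\theta$ along the projection $TG^l\to T$. For $y\in T_1$, let $C(y)$ be its centraliser in $G_1$, and $\Phi_y^+$ a set of positive roots of $C(y)$. Write $\rk$ for the split rank.

\begin{thm}[{\cite[Theorems~3.1 and 4.4, Remark~4.6]{CS23}}]\label{thm:CS}
Let $r\geq2$. If $r$ is even, then $|R_T^\theta|=\Ind_{(TG^l)^F}^{G^F}\widetilde\theta$. If $r$ is odd, then the representation of $(T^1G^{l'})^F$ induced from $\widetilde\theta|_{(T^1G^l)^F}$ is a multiple of a single irreducible one. The latter has an extension $\kappa$ to $(TG^{l'})^F$ such that $|R_T^\theta|=\Ind_{(TG^{l'})^F}^{G^F}\kappa$ and
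$$\mathrm{Tr}(y,\kappa)=(-1)^{\rk\, G_1+\rk\, C(y)}\,q_0^{\#\Phi_y^+}\,\theta(y)\qquad(y\in T_1^F).$$
\end{thm}

\section{Types, characters, and sheaves}\label{sec:local}

We attach to a local datum $R$ an irreducible representation $\rho(R)$ of $K$. If $R$ is strongly generic, put
$$\rho(R):=|R_T^{\theta'}|\otimes(\eta\circ\det).$$
If $R$ is split, number its members so that, for every $c$, the classes of the equivalence relation $c(\theta_i/\theta_j)\leq c$ are intervals. Put $c_{ij}=c(\theta_i/\theta_j)$. Let $J\subseteq K$ be the group of matrices whose $(i,j)$-entry is divisible by $\varpi^{\lfloor c_{ij}/2\rfloor}$ for $i<j$, and by $\varpi^{\lceil c_{ij}/2\rceil}$ for $i>j$. The character $\theta$ extends to $J$, trivially on root subgroups, and we put
$$\rho(R):=\Ind_J^K\theta.$$
This representation is irreducible, and $(J,\theta)$ is a cover of $(T(\cO),\theta)$: for every smooth $\pi$, the space $\Hom_J(\theta,\pi)$ is isomorphic to the $\theta$-eigenspace of $T(\cO)$ in the Jacquet module of $\pi$. See \cite{How,Roc}, and \cite{BK99} for arbitrary residue characteristic. For subsets of $R$ we use the same $\eta$, or the induced numbering.

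\begin{prop}\label{prop:type}
Let $R$ be strongly generic or split, and put $\rho=\rho(R)$.
\begin{itemize}
\item[(i)] An irreducible representation of $\GL_n(k)$ contains $\rho$ if and only if its inertial type is $R$. It then contains $\rho$ exactly once.
\item[(ii)] Let $Q,Q'$ be parabolic subgroups with the same block diagonal Levi subgroup $M=\prod\GL_{n_i}$. Let $\pi_i$ be irreducible of inertial type $R_i$, where $R=\bigsqcup R_i$. Then $\Ind_Q(\otimes\pi_i)$ contains $\rho$ exactly once, and the functions in this copy of $\rho$ map $K$ into the $\otimes\rho(R_i)$-isotypic part of $\otimes\pi_i$. After restricting functions to $K$, the standard intertwining operator $\Ind_Q\to\Ind_{Q'}$ acts on this copy by a non-zero map which is independent of unramified twists of the $\pi_i$.
\end{itemize}
\end{prop}

\begin{proof}
Distinct members of the supercuspidal support of a representation of inertial type $R$ are not unramified twists of each other. So the induced representations in question are irreducible.

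\vspace{2mm} (i) In the split case this follows from the cover property, as the $\theta_i$ are distinct. Let $R$ be strongly generic of level $r$; after twisting we may assume $\eta=1$. We first show that
\begin{equation}\label{eq:invariants}
\pi^{K^r}\cong\rho\quad\text{for $\pi$ irreducible of inertial type $R$.}
\end{equation}
Suppose that $T$ is elliptic. Then (DL2) implies:
\begin{itemize}
\item[($*$)] if $N$ is the unipotent radical of a proper parabolic subgroup containing the diagonal torus, then $\rho$ has no non-zero vector fixed by $N\cap K^{r-1}$.
\end{itemize}
By (DL3) and Mackey's formula, $\pi^{K^r}$ is a sum of terms indexed by diagonal matrices $a\in K\backslash\GL_n(k)/k^\times K$. The term of $a$ vanishes unless $\rho$ has a vector fixed by $K\cap a^{-1}K^ra$. For $a\notin k^\times K$ this group contains some $N\cap K^{r-1}$. So \eqref{eq:invariants} holds in this case. For general $T$, the representation $\pi$ is induced from supercuspidal representations of the preceding kind. Taking $K^r$-invariants commutes with parabolic induction, so \eqref{eq:invariants} follows from (DL1).

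\vspace{2mm} Conversely, let $\pi$ contain $\rho$, and let $\{\pi_i'\}$ be its supercuspidal support. Then $\rho$ occurs in the parabolic induction, over $\cO/\varpi^r$, of some irreducible constituents $\rho_i'$ of the $(\pi_i')^{K^r}$. If $r=1$, the $\rho_i'$ are cuspidal. If $r\geq2$, their characteristic polynomials multiply to that of $\rho$, so they are separable and pairwise coprime. They are also irreducible, because a supercuspidal representation contains no split stratum \cite[\S8.2]{BK93}. In both cases (DL2) gives $\rho_i'=|R_{T_i'}^{\theta_i''}|$ with $T_i'$ elliptic, and (DL3) says that the inertial type of $\pi_i'$ is given by $\theta_i''$. By (DL1), the pair $(\prod T_i',\otimes\theta_i'')$ is conjugate to $(T,\theta)$. Hence $\pi$ has inertial type $R$.

\vspace{2mm} (ii) The multiplicity is given by (i). In the strongly generic case (with $\eta=1$) put $J'=K^r$, and take $v\neq0$ in $\otimes\pi_i$ fixed by $J'\cap M$. In the split case, let $J'$ be the conjugate of $J$ by a permutation matrix for which $J'\cap M$ is the product of the groups attached to the $R_i$, and let $v$ be a $\theta$-eigenvector of $J'\cap M$. In both cases $v$ is $\otimes\rho(R_i)$-isotypic, and $J'$ has an Iwahori decomposition with respect to $Q$.

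There is therefore a unique function $f\in\Ind_Q(\otimes\pi_i)$, supported on $QJ'$, with $f(1)=v$, on which $J'$ acts trivially, respectively by $\theta$. It generates the copy of $\rho$, by \eqref{eq:invariants} or by Frobenius reciprocity. This proves the statement on values. Let $N^-$ be the unipotent radical opposite to that of $Q$, and $N'$ that of $Q'$. Since $N^-\cap QJ'=N^-\cap J'$, the image of $f$ under the intertwining operator has the value
$$\int_{N'\cap N^-}f(u)\,du=\mathrm{vol}(N'\cap N^-\cap J')\cdot v$$
at $1$. This is non-zero and independent of the twist. By multiplicity one, it determines the operator on $\rho$.
\end{proof}

We shall also need to know where the Whittaker functions of this type are non-zero. Let $\psi$ be an additive character of $k$, trivial on $\cO$ but not on $\varpi^{-1}\cO$. It defines the usual character $u\mapsto\psi(\sum u_{i,i+1})$ of the upper unitriangular group $U$.

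\begin{lemm}\label{lemm:Whittaker}
Let $R$ be strongly generic of level $r$, let $\pi$ be irreducible of inertial type $R$, and let $\lambda\ne0$ be a Whittaker functional on $\pi$. Put $a=\mathrm{diag}(\varpi^{-r(n-1)},\dots,\varpi^{-r},1)$. Then $\lambda\circ\pi(a)$ is non-zero on $\rho(R)\subseteq\pi$.
\end{lemm}

\begin{proof}
Assume $\eta=1$. If $\pi$ is supercuspidal, then by (DL3) and the Iwasawa decomposition, $\lambda\circ\pi(b)$ is non-zero on $\rho(R)$ for some $b=\mathrm{diag}(\varpi^{e_1},\dots,\varpi^{e_n})$. So $\rho(R)$ contains the character $\psi(\sum\varpi^{e_i-e_{i+1}}u_{i,i+1})$ of $U\cap K$. As $K^r$ acts trivially, $e_i-e_{i+1}\geq-r$ for all $i$. A strict inequality would contradict ($*$) for the $i$-th maximal parabolic subgroup. Thus $b\in k^\times a$.

\vspace{2mm} In general write $\pi=\Ind_{Q^-}\pi_M$, with $\pi_M$ supercuspidal and $Q^-$ opposite to a standard parabolic subgroup $MN$. On functions supported in $Q^-N$ the functional is $\int_N\lambda_M(f(u))\psi(u)^{-1}du$. Take $f\in\pi^{K^r}$ supported on $Q^-K^r$, with $f(1)=v$. Since $\psi$ is trivial on $a(N\cap K^r)a^{-1}$, the value $\lambda(\pi(a)f)$ is a non-zero multiple of $\lambda_M(\pi_M(a)v)$. Each block of $a$ has the same shape as $a$, up to a scalar, so this is non-zero for a suitable $v$.
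\end{proof}

Now let $R$ be an admissible datum on $X$. For each $m$, let $\rho_m$ be the tensor product of the representations $\rho(R_x)$ over the closed points $x$ of $S\otimes\F_{q^m}$. Choose an effective divisor $\Delta$, supported on $S$, whose multiplicities are at least all the conductors involved. Then $\rho_m$ is a representation of $G_\Delta(\F_{q^m})$, where $G_\Delta$ is the Weil restriction of $\GL_n$ from $\Delta$ to $\F_q$. Let $\chi_m$ be its character. The next proposition is where the algebraisation enters.

\begin{prop}\label{prop:sheaf}
There is a connected linear algebraic group $H$ over $\F_q$ such that the functions $\#H(\F_{q^m})\cdot\chi_m$ form a trace function on $G_\Delta$.
\end{prop}

\begin{proof}
It is enough to treat one point of $S$. We regard $G$, $T$, $J$ and their subgroups as groups over $\F_q$, by Weil restriction. By class field theory, the character of $T(\F_{q^m})$ attached to $R$ is $\theta_m=\theta\circ\mathrm{Norm}$. This is a trace function, given by a rank one summand of the direct image of the constant sheaf under the Lang isogeny. The same holds for $\eta\circ\det$, so we may assume $\eta=1$ in the strongly generic case.

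\vspace{2mm} If $\xi_m$ is a conjugation-invariant trace function on a connected subgroup $H\subseteq G$, then
$$\#H(\F_{q^m})\cdot(\Ind\,\xi_m)(g)=\sum_{y\in G(\F_{q^m}),\ y^{-1}gy\in H}\xi_m(y^{-1}gy)$$
is a trace function on $G$. This settles the split case, with $H=J$. By Theorem~\ref{thm:CS} it also settles the strongly generic case of even level, with $H=TG^l$.

\vspace{2mm} Let $r\geq3$ be odd. We apply Theorem~\ref{thm:CS} at each point over $\F_{q^m}$, and obtain a representation $\kappa_m$ of $(TG^{l'})^{F^m}$. The restriction of
$$\Ind_{(TG^l)^{F^m}}^{(TG^{l'})^{F^m}}\widetilde\theta_m$$
to $(T^1G^{l'})^{F^m}$ is a multiple of the irreducible restriction of $\kappa_m$. So this induced representation is $\kappa_m\otimes\omega_m$, for a representation $\omega_m$ of the quotient $T_1^{F^m}$.

We evaluate at $y\in T_1^{F^m}$. The cosets fixed by $y$ are the $y$-fixed vectors of $(G^{l'}/T^{l'}G^l)^{F^m}$. There are $q^{2m\#\Phi_y^+}$ of them, and each has a representative commuting with $y$, because the order of $y$ is prime to $q$. Hence the induced character has the value $q^{2m\#\Phi_y^+}\theta_m(y)$. Dividing by the value of $\kappa_m$ gives
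\begin{equation}\label{eq:omega}
\omega_m(y)=(-1)^{\rk_mG_1+\rk_mC(y)}\,q^{m\#\Phi_y^+},
\end{equation}
where $\rk_m$ is the split rank over $\F_{q^m}$. This never vanishes. So we may divide by it, and obtain the identity of class functions
\begin{equation}\label{eq:character}
\chi_m=\Ind_{(TG^l)^{F^m}}^{G^{F^m}}\bigl(\widetilde\theta_m\cdot\omega_m^{-1}\bigr).
\end{equation}

It remains to see that $\omega_m^{-1}$ is a trace function on $T_1$. Stratify $T_1$ according to the subgroup $C(y)$, and consider a stratum whose $F$-orbit has length $t$. Then $C=C(y)$ is defined over $\F_{q^t}$. We have $(-1)^{\rk_{tj}C}=(-1)^{\dim T_1}\det(\phi)^j$, where $\phi$ is the finite order automorphism induced by $F^t$ on the character lattice of a maximally split torus of $C$. The same applies to $G_1$. So on this stratum \eqref{eq:omega} equals $(\pm q^{t\#\Phi_y^+})^{j}$ for $m=tj$, with a sign independent of $j$ and $y$. Its inverse is the trace of a geometrically constant sheaf of rank one, as required.

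\vspace{2mm} Finally let $r=1$. By \cite{Lus90} and \cite[Theorem~5.5]{Sho}, for all $q$, the functions $R_T^{\theta_m}$ are, up to a fixed sign, the Frobenius traces of one complex. It is the intermediate extension of the local system defined by $\theta$ on the regular semisimple locus. The sign $(-1)^{\rk_mG_1+\rk_mT_1}$ of $R_T^{\theta_m}$ has the form $(\pm1)^m$, as above.
\end{proof}

\section{On counting the Frobenius fixed points}\label{sec:count}

Let $R$ be admissible of rank $n$. Fix an integer $w>0$ with $2w>2g_X-2+\deg\Delta$, and put
$$P(\nu)=w\,\nu(n-\nu).$$
A vector bundle of rank $n$ and degree $0$ is \emph{bounded} if its Harder--Narasimhan polygon lies below $P$; equivalently, every subbundle of rank $\nu$ has degree $\leq P(\nu)$. Let $\mathbf K$ be the standard maximal compact subgroup of $\GL_n(\A)$, and let $\GL_n(\A)^0$ be the subgroup of elements of degree $0$. Consider
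$$\cA:=\Hom_{\mathbf K}\bigl(\rho_1,\ C_c^\infty(\GL_n(\K)\backslash\GL_n(\A)^0)\bigr),$$
and let $\cA^{\leq P}$ be the subspace of elements supported on bounded bundles. We define $D_R(m)$ to be the dimension of the corresponding space for $X\otimes\F_{q^m}$ and $\rho_m$.

\begin{prop}\label{prop:geometric}
$D_R$ is a Lefschetz function.
\end{prop}

\begin{proof}
By Weil's description of vector bundles,
$$D_R(m)=\sum_{\cE}\frac1{\#\mathrm{Aut}(\cE)}\sum_{\gamma\in\mathrm{Aut}(\cE)}\chi_m(\gamma|_\Delta),$$
where $\cE$ runs over the bounded bundles on $X\otimes\F_{q^m}$. Choose a line bundle $\mathcal L$ on $X$ such that, for all bounded $\cE$ on $\overline X$, the bundle $\cE\otimes\mathcal L$ is globally generated and has no $H^1$. The dimension $j$ of its space of sections is then constant. The theory of Quot schemes provides a scheme $Y$ of finite type over $\F_q$ which parametrises bounded bundles $\cE$, together with a basis of $H^0(\cE\otimes\mathcal L)$, a trivialisation of $\cE|_\Delta$, and an automorphism $\gamma$. Restricting $\gamma$ to $\Delta$ gives a morphism $Y\to G_\Delta$, $y\mapsto\gamma_y$, and
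$$D_R(m)=\frac{1}{\#\GL_j(\F_{q^m})\cdot\#G_\Delta(\F_{q^m})}\sum_{y\in Y(\F_{q^m})}\chi_m(\gamma_y).$$
By Proposition~\ref{prop:sheaf}, this is a Lefschetz function divided by the order of a connected linear algebraic group. It is also an integer, so Lemma~\ref{lemm:Borel} applies.
\end{proof}

A \emph{decomposition} of $R$ is an unordered collection $\mathbf R=\{R_a\}_{a\in A}$ of families $R_a=(R_{a,s})_{s\in\overline S}$, such that $R_s=\bigsqcup_aR_{a,s}$ and $n_a:=\#R_{a,s}$ is positive and independent of $s$. We do not ask the $R_a$ to be $F$-stable. For $a\neq b$ put
\begin{equation}\label{eq:h}
h_{ab}:=(2g_X-2)n_an_b+\sum_{s\in\overline S}\ \sum_{\theta\in R_{a,s},\ \theta'\in R_{b,s}}c(\theta/\theta').
\end{equation}
If $\cV_a\in E(R_a)$ and $\cV_b\in E(R_b)$, the Grothendieck--Ogg--Shafarevich formula gives $h_{ab}=\dim H^1_c(\overline X\setminus\overline S,\cV_a\otimes\cV_b^\vee)\geq0$. For $I\subseteq A$, let $h(I)$ be the sum of the $h_{ab}$ over the unordered pairs $\{a,b\}$ which meet $I$, and let $n_I=\sum_{a\in I}n_a$. Define the finite set
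$$\Pi(\mathbf R):=\Bigl\{d\in\Z^A\ \Big|\ \sum_{a\in A}d_a=h(A),\quad\sum_{a\in I}d_a\leq P(n_I)+h(I)\ \text{ for all }I\subseteq A\Bigr\}.$$
Frobenius acts naturally on
$$\mathcal Y(R):=\bigsqcup_{\mathbf R}\ \Pi(\mathbf R)\times\prod_{a\in A}E(R_a).$$

\begin{lemm}\label{lemm:spectral}
For every $m\geq1$ we have $D_R(m)=\#\mathcal Y(R)^{F^m}$.
\end{lemm}

We postpone the proof to Section~\ref{sec:spectral}, and deduce the main result.

\begin{thm}\label{thm:main}
Let $R$ be an admissible ramification datum. There are finitely many integers $a_i$ and Weil numbers $\beta_i$, the latter being algebraic integers, such that
$$C_R(m)=\#\Pic_X^0(\F_{q^m})\cdot\sum_ia_i\beta_i^m\qquad\text{for all }m\geq1.$$
In particular $C_R$ is a Lefschetz function, and $\exp\bigl(\sum_mC_R(m)u^m/m\bigr)$ is a rational function.
\end{thm}

\begin{proof}
We first show that $E(R)$ is a Lefschetz set, by induction on $n$ and for all finite fields at once. By Proposition~\ref{prop:geometric} and Lemma~\ref{lemm:spectral}, $\mathcal Y(R)$ is a Lefschetz set. The decomposition with one member has $\Pi=\{0\}$, and contributes $E(R)$. So it suffices to treat the complement of $E(R)$.

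\vspace{2mm} This complement maps to the finite set of pairs $(\mathbf R,d)$ with $\#A\geq2$ and $d\in\Pi(\mathbf R)$. Take such a pair, and let $t$ be the length of its $F$-orbit. Then $F^t$ acts on the fibre $\prod_aE(R_a)$ and permutes its factors. If $a$ lies in a cycle of length $t'$, then $R_a$ is an admissible datum over $\F_{q^{tt'}}$ of rank $<n$. So $(E(R_a),F^{tt'})$ is a Lefschetz set. Now apply Lemma~\ref{lemm:cyclic}, first to each cycle of factors and then to the orbit of $(\mathbf R,d)$. This completes the induction.

\vspace{2mm} The $F^m$-fixed local systems of rank one on $\overline X$ form a group $\Gamma$, dual to $\Pic^0_X(\F_{q^m})$. It acts on $E(R)^{F^m}$ by tensor product. Taking determinants shows that every stabiliser is killed by $n$, so has order dividing $n^{2g_X}$. Hence $n^{2g_X}C_R(m)/\#\Gamma$ is an integer. Lemma~\ref{lemm:Borel}, applied to $C_R(m)/\#\Pic^0_X(\F_{q^m})$, gives the assertion.
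\end{proof}

\begin{coro}\label{coro:extension}
Let $R$ be any ramification datum in the sense of Definition~\ref{defi:datum}, and let $F^e$ fix every point of $\overline S$ and every character in $R$. Then the conclusion of Theorem~\ref{thm:main} holds over $\F_{q^e}$.
\end{coro}

\begin{proof}
Over $\F_{q^e}$ the datum is split at every point.
\end{proof}

\begin{remark}
Here is the simplest instance of Lemma~\ref{lemm:spectral} with a non-zero Eisenstein term. Take $X=\mathbb P^1$, $n=2$, and three rational points with tame split monodromy. Suppose that exactly one decomposition $\{R_1,R_2\}$ is realised by local systems of rank one. Then $h_{12}=1$ and $\#\Pi(\mathbf R)=2w+2$. On the other side, $D_R(m)$ counts one indecomposable parabolic bundle and $2w+1$ decomposable ones. So $C_R(m)=0$, in agreement with the irreducibility criterion for hypergeometric sheaves.
\end{remark}

\section{Proof of Lemma~\ref{lemm:spectral}}\label{sec:spectral}

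After replacing $\F_q$ by $\F_{q^m}$, we may assume $m=1$; write $\rho=\rho_1$. For a parabolic subgroup $Q=MN$ with blocks of sizes $\nu_1,\dots,\nu_j$, an element $g\in\GL_n(\A)$ defines a bundle with a flag. The degrees of the successive quotients form the \emph{multidegree} $\delta(g)\in\Z^j$.

\vspace{2mm} We use the following standard facts \cite[I.2.9, I.3.7, II.1, II.2]{MW}. In a fixed multidegree, cusp forms on $M$ have compact support. A smooth function is zero if the cuspidal parts of all its constant terms $f_Q$ (including $Q=\GL_n$) are zero. By duality, $\cA$ is therefore spanned by the pseudo-Eisenstein series of cusp forms restricted to a single multidegree. This gives an orthogonal decomposition
$$\cA=\bigoplus_\xi\cA_\xi$$
over the cuspidal data $\xi=\{\pi_1,\dots,\pi_j\}$, each $\pi_i$ being taken up to twist. The cuspidal parts of the constant terms of an element of $\cA_\xi$ belong to $\xi$.

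\vspace{2mm} By Proposition~\ref{prop:type}, $\cA_\xi=0$ unless the $\pi_i$ are unramified outside $S$ and their inertial types add up to $R$. By Theorem~\ref{thm:Laf}, the remaining $\xi$ correspond bijectively to the $F$-stable collections $\{\cV_a\}_{a\in A}$, where $\cV_a\in E(R_a)$ for a decomposition $\mathbf R$. Here $\pi_i$ corresponds to an $F$-orbit $A_i\subseteq A$, of length $t_i$. We will show that $\cA^{\leq P}$ is the sum of its intersections with the $\cA_\xi$, and that
\begin{equation}\label{eq:goal}
\dim(\cA_\xi\cap\cA^{\leq P})=\#\Pi(\mathbf R)^F.
\end{equation}
Summing over $\xi$ then proves the lemma.

\begin{lemm}\label{lemm:support}
An element $f\in\cA$ lies in $\cA^{\leq P}$ if and only if, for every $Q$, the cuspidal part of $f_Q$ is supported in the multidegrees satisfying
$$\delta_1+\dots+\delta_i\leq P(\nu_1+\dots+\nu_i)\qquad\text{for all }i.$$
In particular, $\cA^{\leq P}=\bigoplus_\xi(\cA_\xi\cap\cA^{\leq P})$.
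\end{lemm}

\begin{proof}
If $\delta(g)$ violates an inequality, no bundle in $N(\A)g$ is bounded. This proves necessity.

Conversely, assume the condition. Let $Q=MN$ be the maximal parabolic subgroup with first block of size $\nu$. Applying the condition to all parabolic subgroups inside $Q$, we find that $f_Q$ vanishes wherever $\delta_1>P(\nu)$. Now let $\cE$ be an unbounded bundle, and choose $\nu$ at which its polygon exceeds $P$ by the largest amount. At $\nu$ its slope drops at least as much as that of $P$, namely by $2w$. So $\cE$ has a subbundle $\cE'$ of rank $\nu$ and degree $>P(\nu)$, with
$$\mu_{\min}(\cE')-\mu_{\max}(\cE/\cE')\geq2w>2g_X-2+\deg\Delta.$$
By Serre duality, $H^1(\mathcal{H}om(\cE/\cE',\cE')(-\Delta))=0$. If $g$ represents the flag $\cE'\subset\cE$, this says that $N(\A)=N(\K)\cdot(N(\A)\cap g\mathbf K(\Delta)g^{-1})$, where $\mathbf K(\Delta)$ is the principal congruence subgroup. Hence $f(g)=f_Q(g)=0$.
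\end{proof}

Fix $\xi$ as above. Choose each $\pi_i$ with central character of finite order, and let $\nu_i$ be its rank. As $S\neq\emptyset$ and the characters in $R_s$ are distinct, no two $\pi_i$ are twists of each other. Let $\rho^{(i)}$ be the product of the local types attached to $\pi_i$; it occurs once in $\pi_i$. Put
$$e_i:=\sum_{\{a,b\}\subseteq A_i}h_{ab}.$$
Since $F$ is transitive on $A_i$, we have $2e_i\equiv0\pmod{t_i}$.

\begin{lemm}\label{lemm:degree}
A non-zero cusp form $\phi\in\rho^{(i)}\subseteq\pi_i$ has non-zero restriction to degree $\delta$ if and only if $\delta\equiv e_i\pmod{t_i}$.
\end{lemm}

\begin{proof}
We drop the index $i$ from $\pi_i,\nu_i,t_i,e_i$. For $\zeta^t=1$, multiplication by $\zeta^{\deg}$ preserves $\pi$, by the multiplicity one theorem. It commutes with the maximal compact subgroup, so it is a scalar on $\rho^{(i)}$. Hence $\rho^{(i)}$ is supported on a single class of degrees modulo $t$.

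Suppose that $\phi$ vanishes in a degree $\delta$ of that class. Translating by a central id\`ele of degree one, we see that $\phi$ vanishes on $\delta+\nu\Z$, so $\sum_{\zeta^\nu=1}\zeta^{\deg-\delta}\phi=0$. The terms of this sum are equal on each coset of the $t$-th roots of unity, and different cosets give different cuspidal representations. This is a contradiction.

\vspace{2mm} To identify the class, it suffices to find one point at which the Whittaker function of a member of $\rho^{(i)}$ is non-zero. This is a local question. Normalising the local additive characters translates the point by a diagonal id\`ele of degree $\pm(g_X-1)\nu(\nu-1)\equiv0\pmod t$. Outside $S$ we then take the identity. At a strongly generic $x\in S$ we take the matrix of Lemma~\ref{lemm:Whittaker}. The valuation of its determinant is minus the sum of $c(\theta/\theta')$ over the unordered pairs in the inertial type of $\pi_x$. At a split $x$, the component $\pi_x$ has no non-trivial unramified self-twist. So $t\mid\deg x$, and any contribution of $x$ is zero modulo $t$.

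The class is therefore that of $\pm\sum_s\sum_{\{\theta,\theta'\}}c(\theta/\theta')$, where $\{\theta,\theta'\}$ runs over the pairs in $\bigsqcup_{a\in A_i}R_{a,s}$. The pairs lying within one $R_a$ give the same total for each $a\in A_i$, so they contribute a multiple of $t$. By \eqref{eq:h}, the other pairs contribute $e-(g_X-1)n_a^2\,t(t-1)\equiv e$. Finally $-e\equiv e\pmod t$.
\end{proof}

Let $M=\prod_i\GL_{\nu_i}$. Each ordering $\sigma$ of $\{1,\dots,j\}$ defines a parabolic subgroup $Q_\sigma$ with Levi subgroup $M$. By Proposition~\ref{prop:type}, the space $\Hom_{\mathbf K}(\rho,\Ind_{Q_\sigma}(\otimes\pi_i))$, with normalised induction, is a line. Choose a generator $\phi_\sigma$, viewed as a vector-valued function on $\GL_n(\A)$, and let $\phi_{\sigma,\delta}$ be its part in multidegree $\delta$. Here the coordinates of $\delta$ are indexed by the $\pi_i$. By Proposition~\ref{prop:type}~(ii) and Lemma~\ref{lemm:degree}, $\phi_{\sigma,\delta}\neq0$ exactly when $\delta$ lies in
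$$\mathcal D:=\prod_i(e_i+t_i\Z).$$
The space $\cA_\xi$ is spanned by the pseudo-Eisenstein series $\Eis_{\sigma,\delta}$ of the $\phi_{\sigma,\delta}$, for $\delta\in\mathcal D$ with $\sum\delta_i=0$. For $f\in\cA_\xi$, the component of $f_{Q_\tau}$ in the twist class of $\otimes\pi_i$ has the form $\sum_{\delta\in\mathcal D}b_\delta\phi_{\tau,\delta}$. We record it as a formal series
$$c_\tau(f):=\sum_\delta b_\delta z^\delta,\qquad z=(z_1,\dots,z_j).$$
Up to conjugation, the $c_\tau(f)$ account for all the cuspidal parts of constant terms of $f$.

\vspace{2mm} For $i\neq i'$, let $L_{ii'}(u)$ be the Rankin--Selberg $L$-function of $\pi_i\times\pi_{i'}^\vee$ outside $S$, in the variable $u=q^{-s}$. The corresponding sheaf is pure of weight $0$, and has no inertia invariants at $S$. So $L_{ii'}$ is a polynomial with constant term $1$, of degree
$$H_{ii'}:=\sum_{a\in A_i,\ b\in A_{i'}}h_{ab},$$
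and by \cite{Del80} its zeros lie on $|u|=q^{-1/2}$. By Poincar\'e duality, $L_{ii'}(u)$ is a constant multiple of $u^{H_{ii'}}L_{i'i}(1/qu)$. The self-twists show that it is a polynomial both in $u^{t_i}$ and in $u^{t_{i'}}$. Put
$$\Lambda_\sigma(z):=\prod_{i<_\sigma i'}z_i^{H_{ii'}}\,L_{i'i}\Bigl(\frac{z_{i'}}{qz_i}\Bigr)\ \in\ \mathcal R:=\C[z_1^{\pm t_1},\dots,z_j^{\pm t_j}].$$
This is homogeneous of degree $H:=\sum_{i<i'}H_{ii'}$.

\begin{lemm}\label{lemm:model}
After rescaling the $\phi_\tau$, the product $p_f:=c_\tau(f)\Lambda_\tau$ is a Laurent polynomial independent of $\tau$. The map $f\mapsto p_f$ is an isomorphism from $\cA_\xi$ onto the span of the $z^\delta$ with $\delta\in\mathcal D$ and $\sum\delta_i=H$.
\end{lemm}

\begin{proof}
The sum $\sum_{\delta\in\mathcal D}z^{-\delta}\Eis_{\sigma,\delta}$ is the Eisenstein series of $\phi_\sigma$ twisted by $z^{-\deg}$. It converges when $|z_i/z_{i'}|$ is small for all $i<_\sigma i'$. As no two $\pi_i$ are twists of each other, the relevant component of its constant term along $Q_\tau$ comes from a single intertwining operator \cite[II.1.7]{MW}. This operator sends $\phi_\sigma$ to $\mu_{\tau\sigma}(z)\phi_\tau$, for a scalar function $\mu_{\tau\sigma}$. Comparing coefficients gives
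$$c_\tau(\Eis_{\sigma,\delta})=z^\delta\mu_{\tau\sigma}(z).$$
At the points of $S$ the local operators contribute non-zero constants, by Proposition~\ref{prop:type}~(ii). Elsewhere the Gindikin--Karpelevich formula applies. So, for non-zero constants $\gamma'_{\tau\sigma}$ and $\gamma_{\tau\sigma}$,
$$\mu_{\tau\sigma}(z)=\gamma'_{\tau\sigma}\prod_{i<_\sigma i',\ i'<_\tau i}\frac{L_{ii'}(z_i/z_{i'})}{L_{ii'}(z_i/qz_{i'})}=\gamma_{\tau\sigma}\frac{\Lambda_\sigma(z)}{\Lambda_\tau(z)},$$
where the second equality uses Poincar\'e duality. The functional equation of intertwining operators \cite[IV.1.10]{MW} gives $\gamma_{\upsilon\tau}\gamma_{\tau\sigma}=\gamma_{\upsilon\sigma}$, so we can rescale to make every $\gamma_{\tau\sigma}=1$. Then $c_\tau(\Eis_{\sigma,\delta})\Lambda_\tau=z^\delta\Lambda_\sigma$, which proves the first assertion.

\vspace{2mm} The series $c_\tau(f)$ lie in the ring obtained by inverting monomials in the ring of power series in the ratios $z_{i'}/z_i$, where $i'$ is the $\tau$-successor of $i$. This ring is a domain, in which $\Lambda_\tau$ is a unit. So $p_f=0$ forces all $c_\tau(f)=0$, and hence $f=0$.

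For surjectivity, it is enough by homogeneity to show that the $\Lambda_\sigma$ generate the unit ideal of $\mathcal R$. The factor of $\Lambda_\sigma$ indexed by $i<_\sigma i'$ vanishes only where $|z_{i'}|=q^{1/2}|z_i|$. Given $z\in(\C^\times)^j$, choose $\sigma$ along which $|z_i|$ is non-increasing; then $\Lambda_\sigma(z)\neq0$. So the $\Lambda_\sigma$ have no common zero, and the Nullstellensatz applies.
\end{proof}

We can now prove \eqref{eq:goal}. For $I\subseteq\{1,\dots,j\}$, let $\deg_I$ of a series be the largest value of $\sum_{i\in I}\delta_i$ on its support. Let $H(I)$ be the sum of the $H_{ii'}$ over the pairs which meet $I$, and put $\nu_I=\sum_{i\in I}\nu_i$. If $I$ is an initial segment of $\tau$, then $\deg_I$ is additive on products in the domain used above, and $\deg_I\Lambda_\tau=H(I)$. Thus
$$\deg_Ic_\tau(f)=\deg_Ip_f-H(I).$$
By Lemma~\ref{lemm:support}, $f\in\cA^{\leq P}$ if and only if $\deg_Ip_f\leq P(\nu_I)+H(I)$ for every $I$. This is a condition on each monomial of $p_f$ separately. By Lemma~\ref{lemm:model}, the left side of \eqref{eq:goal} is therefore the number of $\delta\in\mathcal D$ with
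\begin{equation}\label{eq:inequalities}
\sum_i\delta_i=H,\qquad\sum_{i\in I}\delta_i\leq P(\nu_I)+H(I)\quad\text{for all }I.
\end{equation}

For $a\in A_i$ put $d_a=(\delta_i+e_i)/t_i$. Since $2e_i\equiv0\pmod{t_i}$, this identifies $\mathcal D$ with $(\Z^A)^F$. We have $h(\bigcup_{i\in I}A_i)=H(I)+\sum_{i\in I}e_i$. So \eqref{eq:inequalities} says that $\sum d_a=h(A)$, and that the function
$$B\longmapsto P(n_B)+h(B)-\sum_{a\in B}d_a$$
is non-negative on the $F$-stable subsets $B\subseteq A$. This function is $F$-invariant. It is also submodular, because $P$ is concave and all $h_{ab}\geq0$. The union of two subsets on which a submodular function is minimal is again such a subset. So the largest minimising subset is $F$-stable, and the function is non-negative on all subsets of $A$. Hence \eqref{eq:inequalities} is equivalent to $d\in\Pi(\mathbf R)^F$. This proves \eqref{eq:goal}, and with it Lemma~\ref{lemm:spectral}. \qed

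\end{document}
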